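# Classical small cancellation groups with property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p$ and every $\lambda>1/4$ we construct an infinite hyperbolic group with Kazhdan's property (T) that has a finite presentation satisfying the classical small cancellation conditions $C(p)$, $C'(\lambda)$ and $T(4)$. Hence there is no $p$ for which all $C(p)$ groups are cubulated, which settles a question going back to Wise. It also follows that the constant $1/4$ in Wise's cubulation theorem for $C'(1/4)$–$T(4)$ groups is sharp. The groups can be given the fixed point property on any prescribed super-reflexive Banach space. We also construct an infinitely presented two-generator $C(p)$ group with the fixed point property on all super-reflexive spaces.

## 1. Introduction

### Previous results

Wise [W] proved that finitely presented $C'(1/6)$ groups and $C'(1/4)$–$T(4)$ groups act properly and cocompactly on CAT(0) cube complexes. In particular, infinite groups of these kinds do not have property (T). Arzhantseva and Osajda [AO] proved that finitely generated, infinitely presented $C'(1/6)$ groups have the Haagerup property.

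Wise's work raised the question of what happens under the non-metric conditions $C(p)$; see also [J1, Question 6.6.4]. The best negative results that we know of are the following.

* Pride [Pr1] found small cancellation groups with property (FA). Jankiewicz [J2] found, for each $n$, a $C'(1/6)$ group with no proper action on an $n$-dimensional CAT(0) cube complex.
* Munro and Petyt [MP] found a $C(6)$ group that is not *cocompactly* cubulated. Their group is virtually special, so it does not have property (T). They write: "It is still open whether there is some $n$ for which all $C(n)$ groups are cocompactly cubulated."
* Infinite Kazhdan groups occur among $C(3)$–$T(6)$ groups [CMS] and among *graphical* small cancellation groups [Gr, OW]. These constructions do not give classical $C(6)$ presentations.

A group has property $(F_X)$ if each of its affine isometric actions on the Banach space $X$ has a fixed point. For every *uniformly curved* $X$, there are infinite hyperbolic groups with $(F_X)$ [LS]. Combined with [MO], this gives an acylindrically hyperbolic group with $(F_X)$ for all uniformly curved $X$; see [DM]. Uniformly curved spaces are super-reflexive, and the converse is an open problem of Pisier.

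### New results

**Theorem A.** *Let $p\in\mathbb N$, let $\lambda>1/4$, and let $X$ be a super-reflexive real Banach space. There is a finite presentation satisfying $C(p)$, $C'(\lambda)$ and $T(4)$ whose group is infinite, torsion-free and hyperbolic, and has properties (T) and $(F_X)$.*

Every action of a Kazhdan group on a CAT(0) cube complex, of any dimension, has a fixed point [NR]. So the question quoted above has a negative answer even without cocompactness or properness, and even after passing to finite-index subgroups. Together with Wise's theorem, Theorem A also gives an exact threshold.

**Corollary.** *For every $p$, an infinite Kazhdan group with a finite $C(p)$–$C'(\lambda)$–$T(4)$ presentation exists if and only if $\lambda>1/4$.*

The condition $T(4)$ is also best possible for long relators. Indeed, $T(5)$ forces all pieces to have length one [Pr2]. So a $T(5)$ presentation with relators of length at least $5$ satisfies $C'(1/4)$–$T(4)$.

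**Theorem B.** *For every $p$ there is an acylindrically hyperbolic group with an infinite two-generator $C(p)$ presentation that has $(F_X)$ for every super-reflexive real Banach space $X$.*

### The method

The key idea comes from Oppenheim's proof that random groups have property (T) above density $1/4$ [O2]. He cuts each relator into four blocks and uses expansion at the corners of the resulting quadrilateral. He then tests the quadrilateral only against cocycles that are harmonic for the *original* generators, so that the internal structure of the blocks can be used.

In that setting every word of a quarter of the relator length is a piece, so $C(p)$ fails for large $p$. We make three changes.

1. Our blocks are walks in a bounded-degree expander on a very large alphabet, as in the derandomization technique of [AKS]. There are few such blocks, yet a harmonic cocycle is almost a martingale along them.
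2. Most two-letter words are then unused. We use them at the corners, and in a tag of $p$ letters appended to each relator. This gives small cancellation.
3. We make one side of the quadrilateral shorter than the opposite side by a small proportion. Martingale growth in uniformly convex spaces (compare [Pi]) makes the cocycle on the long side exceed that on the short side by more than the tag can account for. This replaces the negative eigenvalue used in [O2].

The proof does not rely on any result of [O2].

## 2. Conventions and quoted results

We follow [LyS, Chapter V]. Let $R$ be a set of cyclically reduced words, and let $R^*$ consist of all cyclic permutations of these words and their inverses. A *piece* is a nonempty common prefix of two distinct elements of $R^*$.

* $C(p)$: no element of $R^*$ is a concatenation of fewer than $p$ pieces.
* $C'(\lambda)$: every piece that is a prefix of $r\in R^*$ has length less than $\lambda|r|$.
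* $T(4)$: if $r_1,r_2,r_3\in R^*$ and no two are mutually inverse, then at least one of $r_1r_2$, $r_2r_3$, $r_3r_1$ is reduced as written.

We use the following known results.

**(K1)** A finite $C(7)$ presentation defines a hyperbolic group [GeS]. An infinitely presented $C(7)$ group is acylindrically hyperbolic [GrS].

**(K2)** Suppose that in a $C(6)$ presentation no relator is a proper power, and no relator is a cyclic permutation of another relator or of its inverse. Then the presentation complex is aspherical [LyS, CCH], so the group is torsion-free. If moreover there are more relators than generators, then $H_2\ne0$. In that case the group is nontrivial, and hence infinite.

**(K3)** A countable group has property (T) if and only if it has $(F_{\ell^2})$ [BHV].

**(K4)** A super-reflexive space has an equivalent norm that is uniformly convex, uniformly smooth, and invariant under all surjective linear isometries of the original norm [BFGM, Proposition 2.3]. If $X$ is uniformly convex, then so is $\ell^2(X)$ [D].

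**(K5)** If a linear isometric representation of $\mathrm{SL}_3(\mathbb Z)$ on a uniformly convex space has no nonzero invariant vector, then it has no almost invariant vectors [O1, Theorem 1.2]. For Hilbert spaces this is Kazhdan's theorem, which is all we need for property (T).

Property $(F_{X\oplus\ell^2})$ implies both $(F_X)$ and (T). By (K4), it therefore suffices in Theorem A to obtain $(F_X)$ when **$X$ is uniformly convex and uniformly smooth**. We fix such an $X$ throughout Sections 3–5.

We write $|\cdot|$ for the norms of $X$ and $X^*$. For an $X$-valued random variable $Y$ on a finite probability space, put $\|Y\|=(\mathbb E|Y|^2)^{1/2}$. Conditional expectation does not increase this norm.

Each of these $L^2$-spaces embeds isometrically in $\ell^2(X)$. Hence there is a function $\delta:(0,2]\to(0,1]$, depending only on $X$, such that

$$
\|Y\|,\|Y'\|\le N,\quad \|Y-Y'\|\ge tN
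\quad\Longrightarrow\quad
\Big\|\frac{Y+Y'}2\Big\|\le(1-\delta(t))N. \tag{1}
$$

## 3. Three lemmas

For a finite group $Q$ with its uniform measure and a function $f:Q\to X$, let $\bar f$ denote the mean of $f$.

**Lemma 1 (expanders).** *For every $\varepsilon>0$ there is $d$ with the following property. There are arbitrarily large finite groups $Q$ of even order carrying a symmetric probability measure $\mu$, supported on at most $d$ elements, such that the operator $Mf(s)=\sum_t\mu(t)f(st)$ satisfies*

$$
\|Mf-\bar f\|\le\varepsilon\|f\|\qquad\text{for all } f:Q\to X. \tag{2}
$$

*Proof.* Take $Q=\mathrm{SL}_3(\mathbb F_q)$ with $q$ prime. Let $E$ be the generating set of $\mathrm{SL}_3(\mathbb Z)$ consisting of the twelve elementary matrices $e_{ij}(\pm1)$.

Form the $\ell^2$-sum, over all $q$, of the spaces of mean-zero functions $Q\to X$. It is uniformly convex, and $\mathrm{SL}_3(\mathbb Z)$ acts on it by right translation with no nonzero invariant vector. By (K5) there is $\beta\in(0,1]$, independent of $q$, such that
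$$\max_{t\in E}\|f(\cdot\,t)-f\|\ge\beta\|f\|\qquad\text{whenever }\bar f=0.$$
For such $f$, (1) gives
$$\Big\|\frac1{12}\sum_{t\in E}\frac{f+f(\cdot\,t)}2\Big\|\le\Big(1-\frac{\delta(\beta)}{12}\Big)\|f\|.$$
Choose $a$ with $2(1-\delta(\beta)/12)^a\le\varepsilon$, and let $\mu$ be the $a$-step distribution of this lazy walk. Since $\|f-\bar f\|\le2\|f\|$, we obtain (2) with $d=13^a$. ∎

A *short cycle* in a multigraph is a loop, a pair of parallel edges, or a triangle. The next proof is a switching argument in the style of Erdős and Sachs [ES].

**Lemma 2 (gluing).** *For every $\Delta$, the following holds for all sufficiently large $n$. Let $H$ be a graph of maximum degree at most $\Delta$ without short cycles, whose vertex set is partitioned into eight parts of size $n$. Then there is a map $\kappa$ from $V(H)$ to an $n$-element set, bijective on each part, such that identifying the vertices in each fibre of $\kappa$ gives a multigraph without short cycles.*

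*Proof.* It suffices to identify two parts $U,U'$ without creating a short cycle. We can then do this seven times, since degrees remain at most $8\Delta$.

For a perfect matching $P$ between $U$ and $U'$, let $H+P$ be the multigraph obtained by adding its edges to $H$. Let $n_j(P)$ be the number of cycles of length $j$ in $H+P$ that contain an edge of $P$. Choose $P$ so that $(n_2,\dots,n_6)$ is lexicographically minimal. We claim that this vector is zero.

Otherwise, let $g\le6$ be least with $n_g>0$, and let $uu'\in P$ lie on a cycle of length $g$. Since $n$ is large, some edge $vv'\in P$ is at distance greater than $6$ from $uu'$ in $H+P$. Here $u,v\in U$. Replace these two edges by $uv'$ and $vu'$.

Suppose that a cycle of length at most $g$ uses a new edge. Deleting the new edges from it leaves one or two paths of length at most $5$ in $H+P$. No such path joins $\{u,u'\}$ to $\{v,v'\}$. So both new edges are used, and one of the paths joins $u$ to $u'$. Together with the old edge $uu'$, this path forms a cycle of length less than $g$, which is impossible.

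Thus the switch creates no cycle of length at most $g$, and it destroys one counted by $n_g$. This contradicts minimality and proves the claim.

Now contract the edges of $P$. A short cycle in the result lifts to a cycle of length at most $6$ in $H+P$. By the claim, the lift uses no edge of $P$. It is therefore a short cycle of $H$, a contradiction. ∎

Let $\Gamma$ be generated by a set $S$ of $n$ letters, and let $S^\pm$ be the set of $2n$ formal letters and inverses. Suppose $\Gamma$ acts on $X$ by affine isometries, with linear part $\pi$. Each $o\in X$ gives a cocycle $c_o(g)=g\cdot o-o$, which satisfies
$$c_o(gg')=c_o(g)+\pi(g)c_o(g'),\qquad c_o(g^{-1})=-\pi(g^{-1})c_o(g).$$
With $x$ uniform in $S^\pm$, put
$$v(o)=\mathbb E\,c_o(x),\qquad e(o)=\|c_o(x)\|.$$
The cocycle $c_o$ is *harmonic* if $v(o)=0$. The next lemma is a quantitative form of the harmonic cocycle criterion of [Sh, O2].

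**Lemma 3 (almost harmonic cocycles).** *Let $0<\varepsilon\le1$. If the action has no fixed point, then $|v(o)|<\varepsilon e(o)$ for some $o\in X$.*

*Proof.* Suppose that $\varepsilon e(o)\le|v(o)|$ for all $o$. Let $\delta^*$ be the modulus of convexity of $X^*$, and put $\theta=\delta^*(\varepsilon)/(4n)\in(0,1/4]$.

Given $o$, write $v=v(o)$ and $o'=o+v/2$. Then
$$v(o')=\mathbb E\,\frac{v+\pi(x)v}{2}.$$
We claim that $|v(o')|\le(1-\theta)|v|$.

If not, choose a unit functional $\varphi$ with $\varphi(v(o'))>(1-\theta)|v|$. Then
$$\varphi(v)>(1-2\theta)|v|\ge|v|/2.$$
Also, the $2n$ numbers $|\varphi+\varphi\circ\pi(x)|/2$ are at most $1$ and have average greater than $1-\theta$. So each exceeds $1-2n\theta>1-\delta^*(\varepsilon)$. Hence $|\varphi-\varphi\circ\pi(x)|<\varepsilon$ for every $x\in S^\pm$. It follows that
$$
2\varphi(v)=\mathbb E\,\varphi\big(c_o(x)+c_o(x^{-1})\big)
=\mathbb E\,\big(\varphi-\varphi\circ\pi(x^{-1})\big)(c_o(x))
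\le\varepsilon e(o)\le|v|.
$$
This contradiction proves the claim.

Iterating $o\mapsto o'$ therefore gives a Cauchy sequence. At its limit $v=0$, and hence $e=0$. The limit is a fixed point. ∎

## 4. The presentation

### Parameters

Increasing $p$, we may assume that $p\ge8$ and $4\mid p$. Choose an integer $m\ge2$ with $m/(4m-1)<\lambda$. Put
$$\gamma=\tfrac12\,\delta\big(\tfrac1{2m}\big)\in(0,\tfrac12],$$
and choose a positive integer $b$ such that

$$
\tfrac12\,\gamma\,(1-\gamma)^{-b}\ge p+1. \tag{3}
$$

Set
$$h=2^{b+2},\qquad k=mh,\qquad \ell=4k-h+p,\qquad \varepsilon=\frac{\gamma}{4k}.$$
The integers $h,k,\ell$ are divisible by $4$.

Apply Lemma 1 with this $\varepsilon$ to obtain $Q$ and $\mu$. Write $|Q|=2n$ and $\Omega=(\operatorname{supp}\mu)^{\ell-1}$. The bound $|\Omega|\le d^{\ell-1}$ does not depend on $Q$. We may therefore take $Q$ as large as we wish compared with $\ell$ and $|\Omega|$.

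Each relator will have the form

$$
A_1A_2A_3A_4W,\qquad\text{with factors of lengths } k,\ k,\ k,\ k-h,\ p. \tag{4}
$$

Let
$$J=\{k,2k,3k\}\cup\{\ell-p,\ell-p+1,\dots,\ell\}.$$
Thus $i\in J$ exactly when the cyclically consecutive positions $i,i+1$ do not lie in a common block $A_j$. There are $p+4$ such indices.

### Closed walks in $Q$

For $\omega=(t_1,\dots,t_{\ell-1})\in\Omega$, let $\omega^i$ denote $\omega$ with its $i$th coordinate deleted. We will choose an element $z(i,\omega^i)\in Q$ for each $i\in J\setminus\{\ell\}$ and each value of $\omega^i$. Given these, define

$$
g_i(\omega)=
\begin{cases}
t_i, & i\notin J,\\
t_i\,z(i,\omega^i), & i\in J\setminus\{\ell\},\\
\big(g_1(\omega)\cdots g_{\ell-1}(\omega)\big)^{-1}, & i=\ell.
\end{cases}
$$

**Lemma 4.** *If $|Q|>(\ell|\Omega|)^2$, the elements $z$ can be chosen so that $g_i(\omega)\ne g_{i'}(\omega')$ whenever $i\in J$ and $(i,\omega)\ne(i',\omega')$.*

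*Proof.* Choose the elements $z$ independently and uniformly. An equation in which some variable $z$ occurs exactly once holds with probability $1/|Q|$. Consider one forbidden equation $g_i(\omega)=g_{i'}(\omega')$.

Suppose first that neither index is $\ell$. If $i=i'$ and $\omega^i=\omega'^i$, then $t_i\ne t_i'$ and the equation is false. Otherwise $z(i,\omega^i)$ occurs exactly once.

Suppose next that one index is $\ell$, say $i=\ell$. The left side contains each of $z(k,\omega^k)$ and $z(2k,\omega^{2k})$ exactly once. The right side cannot contain both, since that would force $i'=\ell$ and $\omega'=\omega$. So again some variable occurs exactly once.

A union bound finishes the proof. ∎

Fix such a choice. From now on the elements $z$ are not random. For $(s,\omega)\in Q\times\Omega$, define a closed walk by
$$s_1=s,\qquad s_{i+1}=s_i\,g_i(\omega)\quad(1\le i\le\ell).$$
Then $s_{\ell+1}=s_1$.

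### Letters and relators

Let $G_0\subset Q$ be the set of all the elements $g_i(\omega)$. Let $H$ be the graph on $Q\times\mathbb Z/4$ with edges
$$\{(s,j),(sg,j+1)\},\qquad s\in Q,\quad j\in\mathbb Z/4,\quad g\in G_0.$$
This graph is simple and bipartite, and its degrees are at most $2\ell|\Omega|$.

Choose a function $\operatorname{sgn}:Q\to\{\pm1\}$ that takes each value $n$ times. Partition $V(H)$ into eight parts according to the pair $(\operatorname{sgn}(s),j)$. For $Q$ large, Lemma 2 gives a map $\kappa:V(H)\to S$, where $|S|=n$.

The quotient graph $K$ on $S$ has no short cycles, and its edges correspond bijectively to those of $H$. Its degrees are at most $16\ell|\Omega|$. For use in Section 6, we take $Q$ so large that $K$ has an independent set of size $2p+2$.

For every integer $i$, the map
$$\sigma_i:Q\to S^\pm,\qquad \sigma_i(s)=\kappa(s,\,i\bmod4)^{\operatorname{sgn}(s)},$$
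is a bijection, and $\sigma_{i+4}=\sigma_i$. Define
$$r(s,\omega)=x_1x_2\cdots x_\ell,\qquad x_i=\sigma_i(s_i),$$
and
$$\Gamma=\big\langle\,S\ \big|\ r(s,\omega),\ (s,\omega)\in Q\times\Omega\,\big\rangle.$$

**Proposition 5.** *This presentation satisfies $C(p)$, $C'(\lambda)$ and $T(4)$. The group $\Gamma$ is infinite, torsion-free and hyperbolic.*

*Proof.* The generators underlying two cyclically consecutive letters of a relator are adjacent in $K$. For the last and first letters this uses $4\mid\ell$. Since $K$ has no loops, the relators are cyclically reduced.

Suppose $r_1,r_2,r_3\in R^*$ and cancellation occurs in each of $r_1r_2$, $r_2r_3$, $r_3r_1$. Then the generators underlying the first letters of $r_1,r_2,r_3$ are pairwise adjacent in $K$. This is impossible, since $K$ has no loops or triangles. So $T(4)$ holds.

Call the pair of positions $i,i+1$ in $r(s,\omega)$ *private* if $i\in J$. We claim that the unordered pair of generators at these positions occurs at no other cyclically consecutive positions of any relator.

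Suppose it occurs at positions $i',i'+1$ of $r(s',\omega')$. Since $K$ has no parallel edges, both occurrences come from the same edge of $H$. Each edge of $H$ has a unique orientation along which the second coordinate increases by $1$ modulo $4$. Hence $s_i=s'_{i'}$ and $g_i(\omega)=g_{i'}(\omega')$. Lemma 4 gives $(i,\omega)=(i',\omega')$, and then $s=s'$. This proves the claim.

The two generators in a private pair are distinct, so their order also determines the direction in which the relator is read. Consequently, no piece contains a private pair.

A decomposition of a cyclic relator into pieces must therefore cut all $p+4$ private pairs. This proves $C(p)$. Moreover, every piece has length at most $k$, and
$$\frac k\ell<\frac{k}{4k-h}=\frac m{4m-1}<\lambda.$$
This proves $C'(\lambda)$.

The claim also shows that no relator is a proper power, and that the relators are distinct up to cyclic permutation and inversion. There are $2n|\Omega|>n$ of them. Now apply (K1) and (K2). ∎

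## 5. The fixed point property

Suppose that $\Gamma$ acts on $X$ by affine isometries without a fixed point. By Lemma 3 and rescaling, there is a cocycle $c:\Gamma\to X$ for a linear isometric representation $\pi$ such that

$$
\|c(x)\|=1,\qquad|\mathbb E\,c(x)|\le\varepsilon\qquad(x\text{ uniform in }S^\pm). \tag{5}
$$

We derive a contradiction.

Choose $s$ uniformly in $Q$, and choose $t_1,\dots,t_{\ell-1}$ with law $\mu$, all independently. Write the resulting random relator as in (4). Conditionally on $\omega$, each $s_i$ is a right translate of $s$. Hence:

> **(I)** For each $i$, the element $s_i$ is uniform in $Q$ and independent of $\omega$.

In particular, each letter $x_i$ is uniform in $S^\pm$. Inside a block the steps of the walk are the $t_i$, and the maps $\sigma_i$ have period $4$. So (I) gives:

> **(II)** If $4\mid i$ and the positions $i+1,\dots,i+j$ lie in one block, then the word $x_{i+1}\cdots x_{i+j}$ has the same law as $x_1\cdots x_j$.

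For $0\le j\le k$, put
$$Z_j=c(x_1\cdots x_j),\qquad N_j=\|Z_j\|.$$
By the cocycle identity, (5) and (II), we have $N_1=1$, $N_j\le j$, and

$$
\|c(A_1)\|=\|c(A_2)\|=\|c(A_3)\|=N_k,\qquad\|c(A_4)\|=N_{k-h},\qquad\|c(W)\|\le p. \tag{6}
$$

We prove incompatible lower and upper bounds on $N_k-N_{k-h}$.

### Step 1. The cocycle is almost a martingale along a block

Let $\mathcal F_i$ be the $\sigma$-algebra generated by $s_1,\dots,s_i$, with $\mathcal F_0$ trivial. For $0\le i<k$,
$$Z_{i+1}-Z_i=\pi(x_1\cdots x_i)\,c(x_{i+1}),$$
and the isometry $\pi(x_1\cdots x_i)$ is $\mathcal F_i$-measurable.

By (5), the function $f=c\circ\sigma_{i+1}$ satisfies $\|f\|=1$ and $|\bar f|\le\varepsilon$. The conditional expectation $\mathbb E[c(x_{i+1})\mid\mathcal F_i]$ equals $Mf(s_i)$ if $i\ge1$, and equals $\bar f$ if $i=0$. By (2), its norm is at most $2\varepsilon$. Summing the increments and using the tower property gives

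$$
\big\|\mathbb E[Z_j\mid\mathcal F_i]-Z_i\big\|\le2k\varepsilon=\gamma/2\qquad(0\le i\le j\le k). \tag{7}
$$

Taking $i=1$, we get

$$
N_j\ge1-\gamma/2\ge1/2\qquad(1\le j\le k). \tag{8}
$$

Taking $i=0$ bounds the mean of $c(A_1)$, and hence that of $c(A_3)$ by (II).

The same argument applies to $A_1^{-1}$. Indeed, by (I) and the symmetry of $\mu$, the sequence $s_k,s_{k-1},\dots,s_1$ is again a $\mu$-walk with uniform starting point. The maps $s\mapsto\sigma_i(s)^{-1}$ are again bijections onto $S^\pm$. Thus

$$
|\mathbb E\,c(A_3)|\le2k\varepsilon,\qquad|\mathbb E\,c(A_1^{-1})|\le2k\varepsilon. \tag{9}
$$

### Step 2. The lower bound

Let $u$ be a positive multiple of $4$, and let $a$ be an integer with $2\le a\le m$ and $au\le k$. We claim that

$$
N_{(a-1)u}\le(1-\gamma)\,N_{au}. \tag{10}
$$

Put $i=(a-1)u$, $j=au$ and $Y=\mathbb E[Z_j\mid\mathcal F_i]$. By (II) and the cocycle identity, $\|Z_j-Z_i\|=N_u$ and $N_j\le aN_u\le mN_u$. By (7) and (8),
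$$\|Z_j-Y\|\ge N_u-\frac\gamma2\ge\frac{N_u}2\ge\frac{N_j}{2m}.$$
Both $Z_j$ and $Y$ have norm at most $N_j$, and $Y$ is the conditional expectation of $(Z_j+Y)/2$. So (1) gives
$$\|Y\|\le\Big\|\frac{Z_j+Y}2\Big\|\le(1-2\gamma)N_j.$$
Using (7) and (8) again,
$$N_i\le\|Y\|+\gamma/2\le(1-2\gamma)N_j+\gamma N_j.$$
This proves (10).

Apply (10) with $a=2$ and $u=4,8,\dots,h/2$. Together with (8), this gives $N_h\ge\frac12(1-\gamma)^{-b}$.

Next apply (10) with $u=h$ and $a=2,\dots,m$. This gives $N_k\ge N_h$ and $N_{k-h}\le(1-\gamma)N_k$. By (3),

$$
N_k-N_{k-h}\ge\gamma N_h\ge p+1. \tag{11}
$$

### Step 3. Expansion at the two corners of $A_2$

Let $\mathcal G$ be the $\sigma$-algebra generated by $s_{k+1},\dots,s_{2k}$. It is also generated by $t_{k+1},\dots,t_{2k-1}$ together with either one of $s_{k+1}$ and $s_{2k}$. The word $A_2$ is $\mathcal G$-measurable. We claim that

$$
\big\|\mathbb E[c(A_3)\mid\mathcal G]\big\|\le3k\varepsilon,\qquad
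\big\|\mathbb E[c(A_1^{-1})\mid\mathcal G]\big\|\le3k\varepsilon. \tag{12}
$$

*The first inequality.* Put $\tau=(t_{2k+1},\dots,t_{3k-1})$. The word $A_3$ is determined by $\tau$ and $s_{2k+1}$. So there are functions $F_\tau:Q\to X$ such that
$$c(A_3)=F_\tau(s_{2k+1})=F_\tau(s_{2k}\,t_{2k}\,z),\qquad z=z(2k,\omega^{2k}).$$

Let $\mathcal G'\supset\mathcal G$ be generated by $s_{2k}$ and $\omega^{2k}$. Both $\tau$ and $z$ are functions of $\omega^{2k}$. By (I), the three variables $s_{2k}$, $t_{2k}$ and $\omega^{2k}$ are independent. Therefore
$$\mathbb E[c(A_3)\mid\mathcal G']=Mf(s_{2k}),\qquad\text{where } f=F_\tau(\,\cdot\,z).$$

The function $f$ has the same mean and norm as $F_\tau$. Apply (2) for each value of $\omega^{2k}$, square, and average. This gives
$$\big\|\mathbb E[c(A_3)\mid\mathcal G']-\overline{F_\tau}\big\|\le\varepsilon\|c(A_3)\|\le k\varepsilon.$$

Now condition on $\mathcal G$. By (I), $\tau$ is independent of $\mathcal G$, so $\mathbb E[\overline{F_\tau}\mid\mathcal G]=\mathbb E\,c(A_3)$. The first inequality of (12) follows from (9).

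*The second inequality.* Put $\tau'=(t_1,\dots,t_{k-1})$, and write
$$c(A_1^{-1})=F'_{\tau'}(s_k)=F'_{\tau'}(s_{k+1}\,z'^{-1}\,t_k^{-1}),\qquad z'=z(k,\omega^k).$$

Let $\mathcal G''\supset\mathcal G$ be generated by $s_{k+1}$ and $\omega^k$. By (I) and the symmetry of $\mu$,
$$\mathbb E[c(A_1^{-1})\mid\mathcal G'']=(MF'_{\tau'})(s_{k+1}z'^{-1}).$$

Given $\omega^k$, the element $s_{k+1}z'^{-1}$ is uniform. So by (2) this conditional expectation is within $k\varepsilon$ of $\overline{F'_{\tau'}}$ in norm. Since $\tau'$ is independent of $\mathcal G$, conditioning on $\mathcal G$ and using (9) completes the proof of (12).

### Step 4. The upper bound

In $\Gamma$ we have $A_1A_2A_3=(A_4W)^{-1}$. Expanding $c(A_2A_3)$ in two ways gives
$$
c(A_2)+\pi(A_2)\,c(A_3)-c(A_1^{-1})=\pi(A_1^{-1})\,c\big((A_4W)^{-1}\big).
$$
By (6), the right side has norm at most $N_{k-h}+p$.

Take conditional expectations with respect to $\mathcal G$. Since $A_2$ is $\mathcal G$-measurable,
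$$
\Big\|c(A_2)+\pi(A_2)\,\mathbb E[c(A_3)\mid\mathcal G]-\mathbb E[c(A_1^{-1})\mid\mathcal G]\Big\|\le N_{k-h}+p.
$$
By (6) and (12), the left side is at least $N_k-6k\varepsilon$. Hence
$$N_k-N_{k-h}\le p+6k\varepsilon=p+\tfrac32\gamma<p+1.$$

This contradicts (11), so $\Gamma$ has $(F_X)$. Together with Proposition 5 and the reduction in Section 2, this proves Theorem A. ∎

## 6. Proof of Theorem B

We may assume that $p\ge8$ and $4\mid p$. Take $\lambda=1/3$. Up to renaming generators, there are only countably many finite presentations. So there is a sequence $\Gamma_j=\langle S_j\mid R_j\rangle$, $j\ge1$, of presentations from Section 4 such that, for every super-reflexive $X$, some $\Gamma_j$ has $(F_X)$. Take the sets $S_j$ to be disjoint, and let $K_j$ be the associated graphs.

Choose an independent set of size $2p+2$ in $K_j$. Let $w_j,w_j'$ be positive words of length $p+1$ that together use each vertex of this set once.

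Assign distinct numbers $\nu(a)\in\{3,9,27,\dots\}$ to the letters $a\in\bigsqcup_jS_j$. Define a homomorphism $\psi$ from the free group on these letters to the free group on $x,y$ by
$$\psi(a)=y^{\nu(a)}\,x\,y^{-\nu(a)}.$$
Let
$$
G=\big\langle\,x,y\ \big|\ \psi(r)\ (r\in R_j),\quad x\,\psi(w_j),\quad y\,\psi(w'_j)\quad(j\ge1)\,\big\rangle,
$$
where each relator is replaced by its cyclic reduction.

**Fixed points.** For each $j$, the map $\psi$ induces a homomorphism $\Gamma_j\to G$. Its image contains $x$ and $y$, so it is surjective. Property $(F_X)$ passes to quotients. Hence $G$ has $(F_X)$ for every super-reflexive $X$.

**Small cancellation.** As a cyclic word, each relator alternates between single letters $x^{\pm1}$ and nonzero powers of $y$.

Consecutive letters with underlying generators $a,a'$ contribute the exponent $\nu(a')-\nu(a)$. This number is even and nonzero, and its absolute value determines the pair $\{a,a'\}$. The only other exponents arise at the extra letter $x$ or $y$ in the last two families of relators, and these exponents are odd.

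Consider a private pair of a relator in $R_j$, or one of the $p$ consecutive pairs in $w_j$ or in $w'_j$. Its unordered pair of generators occurs consecutively nowhere else. For private pairs this was shown in Proposition 5. For pairs in $w_j$ and $w_j'$ it holds because they are distinct non-edges of $K_j$.

Such a pair therefore gives a subword $x^{\pm1}y^{q}x^{\pm1}$ for which $|q|$ occurs exactly once among the absolute values of the exponents of maximal $y$-syllables in the presentation. No piece contains such a subword.

Every cyclic relator contains at least $p$ of these subwords, and two of them share at most one letter. A decomposition into pieces must cut each of them between two of its letters, so it has at least $p$ cuts. Thus the presentation satisfies $C(p)$.

**Acylindrical hyperbolicity.** The same uniqueness shows that (K2) applies, so the presentation complex is aspherical. It has two edges and infinitely many 2-cells, so $H_2(G;\mathbb Z)$ has infinite rank. Hence $G$ is not finitely presentable, and it is acylindrically hyperbolic by (K1). ∎

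**Remark.** Using only one index $j$, for which $\Gamma_j$ has property (T), the same construction gives an infinite hyperbolic Kazhdan group with a *finite two-generator* $C(p)$ presentation.
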